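\documentclass[11pt]{amsart}
\usepackage{amsthm, amssymb, amsmath}
\usepackage[a4paper, total={6.5in, 8.5in}]{geometry}
\usepackage[colorlinks=true]{hyperref}

\title{Unbounded growth for rational functions: sums and sums of reciprocals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\begin{document}

\begin{abstract}
Let $f$ be a rational function which is not a polynomial. We prove that for every $b$ there is a $k$ such that all finite sets $A\subset\C$ avoiding the poles of $f$ satisfy
$$\max\{|kA|,|kf(A)|\}\geq |A|^b.$$
For $f(x)=1/x$ we show that the best possible exponent has order $\log\log k$. The sets attaining this order come from class field towers.
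\end{abstract}

\maketitle

\section*{Introduction}

Number fields of large degree and small discriminant have recently produced counterexamples to the unit distance conjecture (due to OpenAI, see \cite{Remarks,Sawin}) and to the sum-product conjecture over $\R$ (due to Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ}). One form of the sum-product phenomenon which survives these examples is unbounded growth. Write $kA$ for the set of sums of $k$ elements of $A$. Bourgain and Chang \cite{BC} proved that for every $b$ there is a $k$ such that any finite set $A$ of integers has at least $|A|^b$ sums or at least $|A|^b$ products of $k$ elements. P\'alv\"olgyi and Zhelezov \cite{PZ} showed that $b$ can be taken of order $\log k/\log\log k$. Unbounded growth is now also known for complex numbers, by work of Mudgal \cite{Mudgal} and of Gowers, Green, Manners and Tao \cite{GGMT}.

These results compare $kA$ with $kf(A)$ for $f=\log$. In this paper we ask which rational functions can replace the logarithm.

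The basic case is $f(x)=1/x$. For an integer $j$, put $A^j=\{a^j:a\in A\}$. Elekes, Nathanson and Ruzsa \cite{ENR} proved that $\max\{|A+A|,|A^{-1}+A^{-1}|\}\gg|A|^{5/4}$ for sets of positive reals. Hanson, Roche-Newton and Rudnev \cite{HRR} obtained the exponent $\frac32-o(1)$ with three summands, one of them subtracted. They also obtained arbitrarily large exponents, but only under the hypothesis that $|A+A-A|\leq|A|^{1+\epsilon}$ with $\epsilon$ small in terms of the exponent; see also Bradshaw \cite{Bradshaw}. To our knowledge, unbounded growth without such a hypothesis was open. We prove it.

\begin{theorem}\label{thm:recip}
There is an absolute constant $c>0$ such that, for all sufficiently large $k$ and all finite $A\subset\C\setminus\{0\}$,
$$\max\{|kA|,|kA^{-1}|\}\geq|A|^{c\log\log k}.$$
\end{theorem}

With a slightly smaller exponent, the same holds for every rational function having a finite pole.

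\begin{theorem}\label{thm:general}
There is an absolute constant $c>0$ with the following property. Let $f\in\C(x)$ be a rational function which is not a polynomial, and let $k$ be sufficiently large in terms of $f$. Then every finite $A\subset\C$ avoiding the poles of $f$ satisfies
$$\max\{|kA|,|kf(A)|\}\geq|A|^{c\frac{\log\log k}{\log\log\log k}}.$$
\end{theorem}

Our third result shows that such slow growth really occurs.

\begin{theorem}\label{thm:construction}
Let $f\in\C[x,x^{-1}]$. There is a constant $C_f$ such that, for all sufficiently large $k$, one can find arbitrarily large finite sets $A\subset\R\setminus\{0\}$ with
$$\max\{|kA|,|kf(A)|\}\leq|A|^{C_f\log\log k}.$$
\end{theorem}

Thus Theorem \ref{thm:recip} is sharp apart from the value of $c$. For Laurent polynomials, Theorem \ref{thm:general} is sharp apart from the triple logarithm and a constant depending on $f$.

\subsection*{Comparing polynomials with other rational functions}
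For $f\in\C(x)$, define
\[
\beta_f(k)=\liminf_{|A|\to\infty}\frac{\log\max\{|kA|,|kf(A)|\}}{\log|A|},
\]
where $A$ runs over finite subsets of $\C$ avoiding the poles of $f$. If $f$ is a polynomial of degree $m\geq1$, then $A=\{1,\dots,n\}$ has $|kf(A)|\leq\prod_{j=1}^m kn^j$. So $\beta_f(k)\leq m(m+1)/2$ for every $k$, and the question has a complete answer.

\begin{corollary}
For $f\in\C(x)$, we have $\beta_f(k)\to\infty$ as $k\to\infty$ if and only if $f$ is not a polynomial. Moreover, $\beta_{1/x}(k)\asymp\log\log k$.
\end{corollary}

\section*{Construction}

As in \cite{BSSZ}, we place a multiplicatively structured set inside a box of algebraic integers. The boxes of units used there give only the exponent $O(\log k/\log\log k)$ for our problem, so we use divisors of a product of small primes instead. We need fields in which all these primes have many prime factors. The next lemma follows the method of Hajir, Maire and Ramakrishna \cite{HMR}, with Frobenius elements of order at most two as in Sawin \cite{Sawin}.

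\begin{lemma}\label{lem:tower}
For every sufficiently large $z$, there are totally real number fields $K$ of arbitrarily large degree $d$ such that the discriminant satisfies $\log\Delta_K\ll d\sqrt z\log z$, and every prime $p\leq z$ lies below at least $d/4$ prime ideals of $K$.
\end{lemma}

\begin{proof}
Put $s=\lceil4\sqrt z\rceil$ and let $D$ be the product of the first $s$ primes congruent to $1$ modulo $4$, so that $\log D\ll\sqrt z\log z$. Let $E=\Q(\sqrt D)$, and let $G$ be the Galois group of the maximal totally real unramified pro-$2$ extension of $E$. We use three classical facts (see \cite{NSW} for the last two). By genus theory, $G$ has generator rank $s-1$. By a theorem of Shafarevich, its relation rank exceeds its generator rank by at most $2$. By the Golod--Shafarevich theorem, a pro-$2$ group with generator rank $g\geq1$ and relation rank at most $g^2/4$ is infinite.

For each prime of $E$ above a prime $p\leq z$, impose the relation that the square of its Frobenius element is trivial. These relations number at most $2z$ and lie in the Frattini subgroup. The quotient therefore has generator rank $s-1$ and relation rank at most $s+1+2z\leq(s-1)^2/4$, so it is infinite. Its finite quotients correspond to totally real fields $K$ of unbounded degree $d$, with $\Delta_K=D^{d/2}$. Every prime of $K$ above a prime $p\leq z$ has local degree at most $4$ over $\Q_p$.
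\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:construction}]
Apply Lemma \ref{lem:tower} with $z=\log k$. Write $\Delta=\Delta_K$, and let $\Pi\leq4^z\leq k^2$ be the product of the primes up to $z$. At least $2^{d\pi(z)/4}$ ideals $\fa$ divide $\Pi\cO_K$. For each of them, Minkowski's theorem provides a nonzero $\alpha_\fa\in\fa$ with
$$|\sigma(\alpha_\fa)|\leq X_\fa:=(N(\fa)\Delta^{1/2})^{1/d}$$
for every embedding $\sigma\colon K\to\R$.

We attach two pieces of data to $\fa$. The first is the integral ideal $\fb=\alpha_\fa\fa^{-1}$. Its norm is at most $\Delta^{1/2}$, so it has at most $\Delta\zeta_K(2)\leq2^d\Delta$ possible values. The second is the vector with entries $\lfloor\log(X_\fa/|\sigma(\alpha_\fa)|)\rfloor$. These are $d$ non-negative integers with sum at most $\frac12\log\Delta$, so again there are at most $2^d\Delta$ possibilities. Since $\sqrt z\log z=o(\pi(z))$, some family of at least
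$$2^{d\pi(z)/4}4^{-d}\Delta^{-2}\geq2^{d\pi(z)/5}$$
ideals has the same data. Fix $\fa_0$ in this family, and let $A$ consist of the ratios $\alpha_\fa/\alpha_{\fa_0}$ as $\fa$ runs over the family. They generate the distinct fractional ideals $\fa\fa_0^{-1}$, whence
\begin{equation}\label{eq:sizeA}
\log|A|\gg d\,\frac{\log k}{\log\log k}.
\end{equation}

If $a\in A$, then $\Pi a$ and $\Pi a^{-1}$ are algebraic integers, and $|\sigma(a)|^{\pm1}\leq e\Pi$ for all $\sigma$. So for $j\neq0$, multiplication by $\Pi^{|j|}$ sends $kA^j$ into the set of algebraic integers whose conjugates are all bounded by $X=k^{6|j|}$. Distinct algebraic integers differ by at least $1$ in some embedding, so this set has at most $(2X+1)^d$ elements (compare \cite[Lemma 3.3]{BSSZ}). Therefore $\log|kA^j|\leq7|j|d\log k$. Finally, $|kf(A)|$ is at most the product of the numbers $|kA^j|$ over the monomials $x^j$ occurring in $f$. Comparing with \eqref{eq:sizeA} and letting $d\to\infty$ proves the theorem.
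\end{proof}

\section*{Lower bounds}

We will show that a set with few sums has a large subset whose ratios have small height, and that such a subset has many sums. To find the subset, we repeatedly split the set according to an absolute value. Splitting by $p$-adic valuations is central to \cite{BC,PZ}, and our use of an extremal choice for an entropy functional is in the spirit of \cite{GGMT}. The outcome can be viewed as a divisor bound. Chang \cite{Chang} proved a bound of that kind for generalised arithmetic progressions of fixed rank.

Throughout this section, $b$ is a sufficiently large integer and
\begin{equation}\label{eq:parameters}
\eta\in\{1/2,\ b^{-4}\},\qquad y=\eta^{-4b},\qquad \log k\geq y^4.
\end{equation}
In particular, $y$ is an integer and $y\geq16^b$. We will take $\eta=1/2$ for Theorem \ref{thm:recip} and $\eta=b^{-4}$ for Theorem \ref{thm:general}. Logarithms are natural, $H$ denotes Shannon entropy and $I$ denotes mutual information. An integer in front of a set always indicates an iterated sumset.

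\subsection*{Heights}
Let $K$ be any number field. For each place $v$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value on $\Q$, and put $w_v=[K_v:\Q_v]/[K:\Q]$. The weights above each place of $\Q$ sum to $1$. The height of $t\in K$ is $h(t)=\sum_vw_v\log^+|t|_v$. For $t\neq0$, the product formula gives
\begin{equation}\label{eq:height}
h(t)=\frac12\sum_vw_v\bigl|\log|t|_v\bigr|.
\end{equation}
If $t$ is a root of a nonzero polynomial $\sum c_ix^i\in K[x]$, then Cauchy's bound at each place and the product formula give
\begin{equation}\label{eq:root}
h(t)\leq\log2+\sum_vw_v\log\max_i|c_i|_v.
\end{equation}
None of our constants will depend on $K$.

\begin{lemma}\label{lem:smallheight}
Let $B\subset K^\times$ be finite, and suppose that $t_0\in K^\times$ satisfies $h(t/t_0)\leq y^3$ for all $t\in B$. Then $|B|^b\leq|kB|$.
\end{lemma}

\begin{proof}
After dilating, we may assume that $t_0=1$. Let $N=\lceil\exp(4by^3)\rceil$, so that $N^b\leq k$. It is enough to show that the sums $\sum_{i=1}^{b}N^{i-1}t_i$ with $t_i\in B$ are distinct. If two different tuples gave the same sum, then $N$ would be a root of a nonzero polynomial $\sum(t_i-t_i')x^{i-1}$. By \eqref{eq:root} this would force $\log N\leq2by^3+2\log2$, which is false.
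\end{proof}

\subsection*{Cuts}
Call a place \emph{small} if it is archimedean or lies above a prime $p\leq y$, and \emph{large} otherwise. Let $B$ be a finite nonempty set and let $g\colon B\to K$. A \emph{cut} of $B$ for $g$ is a partition into nonempty sets
$$B_0=\{t\in B:|g(t)|_v\leq r\},\qquad B_1=\{t\in B:|g(t)|_v>r\},$$
for some place $v$ and some $r>0$, subject to the following condition. Write $q=|B_1|/|B|$, and call this the \emph{proportion} of the cut. If $v$ is small, then at least half of the elements of $B_1$ must satisfy $|g(t)|_v>(y/q)^6r$.

For a positive integer $\Lambda$, define
$$\Psi_{g,\Lambda}(B)=\inf_Y\bigl(H(Y)+\Lambda\,I(t;g(t)+Y)\bigr).$$
Here $t$ is uniform on $B$, and $Y$ runs over finitely supported $K$-valued random variables independent of $t$. Note that $I(t;g(t)+Y)=H(g(t)+Y)-H(Y)$. Let $S_j$ be the sum of $j$ independent copies of $g(t)$. Some $0\leq j<\Lambda$ has $H(S_{j+1})-H(S_j)\leq H(S_\Lambda)/\Lambda$, and the choice $Y=S_j$ shows that
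\begin{equation}\label{eq:psibound}
0\leq\Psi_{g,\Lambda}(B)\leq2\log|\Lambda g(B)|.
\end{equation}

We call the two pairs $(\Lambda,q_*)=(y^8,1-\eta)$ and $(\Lambda,q_*)=(b^2,b^{-4})$ \emph{admissible}. The next lemma is the main step. It says that a cut lowers $\Psi$, on average, by $b$ times the entropy of the cut.

\begin{lemma}\label{lem:cut}
Let $(\Lambda,q_*)$ be admissible and write $\Psi=\Psi_{g,\Lambda}$. Let $B=B_0\cup B_1$ be a partition into nonempty sets, let $q=|B_1|/|B|$, and let $\omega$ be the indicator of the event $t\in B_1$. Then
$$\Psi(B)-(1-q)\Psi(B_0)-q\Psi(B_1)\geq0.$$
If the partition is a cut for $g$ with $q\leq q_*$, then the left side is at least $bH(\omega)$.
\end{lemma}

\begin{proof}
Fix $Y$, and put $Z=g(t)+Y$ and $I_i=I(t;Z\mid\omega=i)$. By the chain rule,
\begin{equation}\label{eq:chain}
H(Y)+\Lambda I(t;Z)=(1-q)\bigl(H(Y)+\Lambda I_0\bigr)+q\bigl(H(Y)+\Lambda I_1\bigr)+\Lambda I(\omega;Z).
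\end{equation}
This proves the first assertion. Now suppose that the partition is a cut, given by $v$ and $r$, with $q\leq q_*$. Put $\epsilon=(q/y)^{10}$. Since $\Lambda\leq y^8$ and $1-q\geq\eta\geq1/y$, we have $\Lambda\epsilon\leq q(1-q)\leq H(\omega)$.

\emph{Step 1: observing $Y$ coarsely.} If $v$ is non-archimedean, let $W$ be the class of $Y$ modulo the subgroup $\{x:|x|_v\leq r\}$. If $v$ is archimedean, use it to embed $K$ in $\C$, and let $W=Y+sG$. Here $s=(y/q)^5r$, and $G$ is an independent standard Gaussian vector in $\C=\R^2$. In both cases $W$ is independent of $t$, and
$$I(t;W\mid Z,\omega=0)\leq\epsilon.$$
Indeed, in the first case $W$ is a function of $Z$ when $\omega=0$. In the second case the law of $W$ given $(t,Z)$ is that of $Z-g(t)+sG$. Its relative entropy with respect to the law of $Z+sG$ is $|g(t)|_v^2/(2s^2)\leq\epsilon$.

It follows that $I(t;Z\mid W,\omega=0)\leq I_0+\epsilon$. Using the conditional laws of $Y$ given $W$ in the definition of $\Psi(B_0)$ and averaging, we get
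$$\Psi(B_0)\leq H(Y)-I(Y;W)+\Lambda I_0+\Lambda\epsilon.$$
By \eqref{eq:chain}, it therefore suffices to prove that
\begin{equation}\label{eq:goal}
(1-q)I(Y;W)+\Lambda I(\omega;Z)\geq(b+1)H(\omega).
\end{equation}

\emph{Step 2: a lower bound for $I(Y;W)$.} Let $p(\cdot\mid x)$ be the density of the observation of $x\in K$, with respect to counting measure or Lebesgue measure, and let $\psi_x=\sqrt{p(\cdot\mid x)}$. Then $\langle\psi_x,\psi_{x'}\rangle=\kappa(x-x')$. Here $\kappa$ is the indicator of $\{x:|x|_v\leq r\}$ in the first case, and $\kappa(x)=\exp(-|x|_v^2/(8s^2))$ in the second. With $Y'$ an independent copy of $Y$, put
$$\mu_x=\E\psi_{x+Y},\qquad\Phi(x)=\langle\mu_x,\mu_0\rangle=\E\kappa(x+Y-Y'),\qquad\gamma=\Phi(0).$$
We have the standard cutoff rate inequality
\begin{equation}\label{eq:cutoff}
I(Y;W)\geq\log(1/\gamma).
\end{equation}
To verify it, let $p$ be the density of $W$, and set $U=p(W)/(\mu_0(W)\psi_Y(W))$ and $V=\mu_0(W)^2/p(W)$. Then $\E U=1$, $\E V=\gamma$ and $I(Y;W)=-\E\log(U^2V)$, so Jensen's inequality applies.

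\emph{Step 3: a test for $\omega$.} We have $\|\mu_x-\mu_{x'}\|^2=2(\gamma-\Phi(x-x'))$. The triangle inequality therefore gives, for all $x\in K$ and all positive integers $j$,
\begin{equation}\label{eq:triangle}
0\leq\gamma-\Phi(x)\leq1-\kappa(x),\qquad\gamma-\Phi(jx)\leq j^2(\gamma-\Phi(x)).
\end{equation}
In particular, $\Phi(g(t))\geq\gamma-\epsilon$ for $t\in B_0$.

Call $t\in B_1$ \emph{far} if $v$ is large or $|g(t)|_v>(y/q)^6r$. At least half of $B_1$ is far. If $t$ is far and $x=g(t)$, then
$$\sum_{j=1}^{y}\kappa(z+jx)\leq2\qquad\text{for all }z\in K.$$
For non-archimedean $v$, this holds because $|jx|_v>r$ for $1\leq j<y$, so at most one term is nonzero. For archimedean $v$, comparison with an integral bounds the sum by $1+\sqrt{8\pi}\,s/|x|_v\leq2$.

Suppose that $\gamma\geq5/y$, and let $J=\lceil4/\gamma\rceil\leq5/\gamma\leq y$. Then $\sum_{j=1}^J\Phi(jx)\leq2$, so $\Phi(jx)\leq\gamma/2$ for some $j\leq J$. By \eqref{eq:triangle}, we conclude that $\Phi(x)\leq\gamma-\gamma^3/50$.

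Given $Z$, toss a coin $\xi$ which equals $1$ with probability $1-\E_{Y'}\kappa(Z-Y')$. Then $I(\omega;Z)\geq I(\omega;\xi)$. Writing $\theta_i=\PP(\xi=1\mid\omega=i)$, we have shown that
\begin{equation}\label{eq:coin}
\theta_0\leq1-\gamma+\epsilon\quad\text{and}\quad\theta_1\geq1-\gamma+\gamma^3/100\qquad\text{if }\gamma\geq5/y.
\end{equation}

\emph{Step 4: the case $q\leq b^{-4}$.} Here $H(\omega)\leq2q\log(1/q)$. If $\gamma\leq1-\sqrt q$, then \eqref{eq:cutoff} gives
$$(1-q)I(Y;W)\geq\sqrt q/2\geq4q^{3/4}\log(1/q)\geq(b+1)H(\omega).$$
Otherwise, \eqref{eq:coin} gives $\theta_1\geq1/101$ and $\PP(\xi=1)\leq q+\theta_0\leq2\sqrt q$. Keeping only the contribution of $\omega=1$ to the mutual information, we find that
$$I(\omega;\xi)\geq q\left(\theta_1\log\frac1{2\sqrt q}-\log2\right)\geq\frac{q\log(1/q)}{300}\geq\frac{H(\omega)}{600}.$$
Since $\Lambda\geq b^2$, this proves \eqref{eq:goal}.

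\emph{Step 5: the case $b^{-4}<q\leq1-\eta$.} Here $\Lambda=y^8$ and $H(\omega)\leq(1-q)\log(e/\eta)$. If $\gamma<5/y$, then \eqref{eq:goal} follows from \eqref{eq:cutoff}, because $\log(y/5)\geq(b+1)\log(e/\eta)$. Otherwise, \eqref{eq:coin} gives $\theta_1-\theta_0\geq y^{-3}$. Pinsker's inequality then yields
$$\Lambda I(\omega;\xi)\geq2y^8q(1-q)(\theta_1-\theta_0)^2\geq2y^2b^{-4}\eta\geq b+1,$$
and \eqref{eq:goal} follows again.
\end{proof}

We can now pass to a large subset with no cuts. On such a subset, all absolute values have short upper tails.

\begin{lemma}\label{lem:tails}
Let $A$ be a finite nonempty set. For $i=1,2$, let $g_i\colon A\to K$, let $(\Lambda_i,q_i)$ be admissible, and suppose that $|\Lambda_ig_i(A)|\leq M$. Then there is a subset $B\subset A$ with $|B|\geq|A|M^{-4/b}$ for which the following holds, with $t$ uniform on $B$. If $i\in\{1,2\}$, and the numbers $r_v>0$ satisfy $\PP(|g_i(t)|_v>r_v)\leq q_i$ for all $v$, then
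$$\sum_vw_v\,\E\log^+\frac{|g_i(t)|_v}{r_v}\leq y^2.$$
\end{lemma}

\begin{proof}
Among the nonempty subsets of $A$ maximising
$$b\log|B|-\Psi_{g_1,\Lambda_1}(B)-\Psi_{g_2,\Lambda_2}(B),$$
choose a smallest one. Comparing $B$ with $A$ and using \eqref{eq:psibound} gives $|B|\geq|A|M^{-4/b}$. For any partition of $B$ as in Lemma \ref{lem:cut}, we have
$$(1-q)\log|B_0|+q\log|B_1|=\log|B|-H(\omega).$$
If the partition were a cut for $g_i$ of proportion at most $q_i$, then by Lemma \ref{lem:cut} one of its parts would also be a maximiser. So there is no such cut.

Fix $i$ and $v$, and let $F(u)=\PP(|g_i(t)|_v>e^u)$ and $u_0=\log r_v$. The expectation to be estimated is $\int_{u_0}^\infty F(u)\,du$. If $v$ is large, the absence of cuts gives $F(u_0)=0$. If $v$ is small, define $u_{j+1}=u_j+6\log(y/F(u_j))$ for as long as $F(u_j)>0$. The absence of cuts gives $F(u_{j+1})<F(u_j)/2$. Since $x\log(y/x)$ increases on $(0,1]$,
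$$\int_{u_0}^\infty F(u)\,du\leq\sum_{j\geq0}6\cdot2^{-j}\log(2^jy)\leq y.$$
The small places have total weight $\pi(y)+1\leq y$, which finishes the proof.
\end{proof}

\subsection*{Completing the proofs}
We use the following notation for a finite nonempty set $B\subset K^\times$, with $t$ uniform on $B$. Let $r_v$ be the least number with $\PP(|t|_v\leq r_v)\geq\eta$, so that
\begin{equation}\label{eq:quantile}
\PP(|t|_v>r_v)\leq1-\eta,\qquad\PP(|t|_v<r_v)<\eta.
\end{equation}
All but finitely many $r_v$ equal $1$. Put
$$\delta(t)=\sum_vw_v\left|\log\frac{|t|_v}{r_v}\right|,\qquad\bar\delta=\E\delta(t),\qquad B'=\{t\in B:\delta(t)\leq2\bar\delta\},$$
and fix $t_0\in B'$. By \eqref{eq:height} we have $h(t/t_0)\leq\frac12(\delta(t)+\delta(t_0))$. Together with Markov's inequality, this gives
\begin{equation}\label{eq:markov}
|B'|\geq|B|/2,\qquad h(t/t_0)\leq2\bar\delta\ \text{ for }t\in B',\qquad\E h(t)\leq h(t_0)+2\bar\delta.
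\end{equation}

We first treat negative powers.

\begin{lemma}\label{lem:monomial}
Let $\ell=y^8$ if $\eta=1/2$, and let $\ell=b^2$ if $\eta=b^{-4}$. Let $m\geq1$, and let $A\subset K^\times$ be a finite nonempty set with $|kA|\leq M$ and $|\ell A^{-m}|\leq M$. Then $|A|\leq2M^{5/b}$.
\end{lemma}

\begin{proof}
In both cases $(\ell,\eta)$ is admissible. Apply Lemma \ref{lem:tails} to $g_1(t)=t$ with the pair $(y^8,1-\eta)$ and to $g_2(t)=t^{-m}$ with the pair $(\ell,\eta)$. For the resulting set $B$, \eqref{eq:quantile} allows us to use the thresholds $r_v$ for $g_1$ and $r_v^{-m}$ for $g_2$. Hence $\bar\delta\leq2y^2$. By \eqref{eq:markov} and Lemma \ref{lem:smallheight}, $|B'|\leq M^{1/b}$. Finally, $|A|\leq2M^{4/b}|B'|$.
\end{proof}

For a general rational function, the pole need not control the lower tail of $|t|_v$. We will see that it can fail to do so only when the elements of the set have much larger height than their ratios, and that in this case the leading term at the pole can be separated from the rest of $f$.

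\begin{lemma}\label{lem:rational}
Let $\eta=b^{-4}$, and let $f(x)=P(x)/(x^mQ(x))$ with $m\geq1$, $P,Q\in K[x]$ and $P(0)Q(0)\neq0$. Suppose that $b$ is sufficiently large in terms of $m$, the degrees of $P$ and $Q$, and an upper bound for the heights of their coefficients. Let $A\subset K^\times$ be a finite nonempty set containing no root of $Q$, with $|kA|\leq M$ and $|kf(A)|\leq M$. Then $|A|\leq4M^{9/b}$.
\end{lemma}

\begin{proof}
In this proof, implied constants depend only on the data listed in the statement. Apply Lemma \ref{lem:tails} to $g_1(t)=t$ and $g_2=f$, both with the pair $(y^8,1-\eta)$, to obtain $B$. It suffices to show that $|B'|\leq2M^{5/b}$.

Let $R_v\geq1$ be a median of $\max\{1,|f(t)|_v\}$. Lemma \ref{lem:tails} gives
\begin{equation}\label{eq:twotails}
\sum_vw_v\,\E\log^+\frac{|t|_v}{r_v}\leq y^2,\qquad\sum_vw_v\,\E\log^+\frac{|f(t)|_v}{R_v}\leq y^2.
\end{equation}
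The relation $P(t)-t^mQ(t)f(t)=0$ and the assumption $P(0)\neq0$ show that $1/t$ is a root of a monic polynomial whose coefficients are fixed affine functions of $f(t)$. By Cauchy's bound, there are numbers $\lambda_v\geq0$ with $\sum_vw_v\lambda_v\ll1$ such that
$$\log(1/|t|_v)\leq\lambda_v+\log^+|f(t)|_v.$$
Consequently,
$$\log^+\frac{r_v}{|t|_v}\leq\mathbf 1_{\{|t|_v<r_v\}}\bigl(\log^+r_v+\log R_v+\lambda_v\bigr)+\log^+\frac{|f(t)|_v}{R_v}.$$
The events $|t|_v\geq r_v$ and $\max\{1,|f(t)|_v\}\geq R_v$ each have probability at least $1/2$. Therefore
$$\sum_vw_v(\log^+r_v+\log R_v)\leq2\E h(t)+2\E h(f(t))\ll\E h(t)+1.$$
Combining these estimates with \eqref{eq:quantile}, \eqref{eq:markov} and \eqref{eq:twotails}, we get
$$\bar\delta\leq2y^2+O\bigl(\eta(h(t_0)+\bar\delta+1)\bigr).$$
As $\eta$ is small, this implies that $\bar\delta\ll y^2+\eta h(t_0)$.

If $\eta h(t_0)\leq y^2$, then $2\bar\delta\leq y^3$, and Lemma \ref{lem:smallheight} gives $|B'|\leq M^{1/b}$. So we may assume that $\eta h(t_0)>y^2$, and hence that
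\begin{equation}\label{eq:gap}
h(t/t_0)+1\ll\eta h(t_0)\qquad\text{for all }t\in B'.
\end{equation}

Let $\ell=b^2$. Suppose that $\sum_{i=1}^{2\ell}\varepsilon_if(t_i)=0$, where $t_i\in B'$ and $\varepsilon_i=\pm1$. Write $\tau_i=t_i/t_0$. Then $t_0$ is a root of the polynomial
$$\sum_{i=1}^{2\ell}\varepsilon_iP(\tau_ix)\prod_{j\neq i}(\tau_jx)^mQ(\tau_jx).$$
If this polynomial were nonzero, then \eqref{eq:root} and \eqref{eq:gap} would give
$$h(t_0)\ll\sum_{i=1}^{2\ell}(h(\tau_i)+1)\ll\ell\eta\,h(t_0)=b^{-2}h(t_0),$$
which is impossible for large $b$. So $\sum\varepsilon_if(\tau_ix)$ vanishes identically. Taking the coefficient of $x^{-m}$ in its Laurent expansion at $0$, we find that $\sum\varepsilon_it_i^{-m}=0$.

Thus a sum of $\ell$ values of $f$ on $B'$ determines the corresponding sum of $(-m)$th powers. It follows that $|\ell(B')^{-m}|\leq|\ell f(B')|\leq M$, and Lemma \ref{lem:monomial} gives $|B'|\leq2M^{5/b}$.
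\end{proof}

\begin{proof}[Proofs of Theorems \ref{thm:recip} and \ref{thm:general}]
We may assume that $|A|\geq2$, so that $M:=\max\{|kA|,|kf(A)|\}\geq k$. After translating $A$ and the variable of $f$, we may write $f=P/(x^mQ)$, where $m\geq1$, $P(0)Q(0)\neq0$, and $xQ(x)$ has no root in $A$.

We reduce to algebraic numbers by specialisation. Let $\mathcal R$ be the $\overline\Q$-algebra generated by the coefficients of $P$ and $Q$. By Noether normalisation, it is integral over a polynomial ring $\overline\Q[u_1,\dots,u_n]$, which we choose independently of $A$. Let $\mathcal R'\subset\C$ be generated by $\mathcal R$, the set $A$, and the inverses of $P(0)$, $Q(0)$, $aQ(a)$ and $a-a'$ for distinct $a,a'\in A$. Since $\mathcal R'$ is a finitely generated domain, every point of $\overline\Q^n$ outside some hypersurface extends to a $\overline\Q$-algebra homomorphism $\mathcal R'\to\overline\Q$. Choose such a point whose coordinates are roots of unity. The equations of integral dependence then bound the heights of the specialised coefficients of $P$ and $Q$ in terms of $f$ alone. The homomorphism is injective on $A$ and cannot enlarge either sumset. Keeping the original value of $M$, we may therefore assume that all our data lie in a number field.

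For Theorem \ref{thm:recip}, take $\eta=1/2$ and $b=\lfloor\frac1{12}\log\log k\rfloor$, and apply Lemma \ref{lem:monomial} with $m=1$. For Theorem \ref{thm:general}, take
$$b=\left\lfloor\frac{\log\log k}{64\log\log\log k}\right\rfloor,\qquad\eta=b^{-4},$$
and apply Lemma \ref{lem:rational}. In both cases \eqref{eq:parameters} holds and we obtain $|A|\leq4M^{9/b}$. Since $M\geq k\geq4^b$, it follows that $M\geq|A|^{b/10}$.
\end{proof}

\section*{Variants}

Lemma \ref{lem:monomial} allows any $m\geq1$, so the proof of Theorem \ref{thm:recip} applies to every negative power. Together with Theorem \ref{thm:construction}, this gives the following.

\begin{theorem}
For every fixed integer $m\geq1$, the function $f(x)=x^{-m}$ has $\beta_f(k)\asymp\log\log k$.
\end{theorem}

We do not know whether the triple logarithm in Theorem \ref{thm:general} can be removed in general, for instance for $f(x)=x^2+1/x$. It comes from the cuts of proportion close to $1$. If $f$ has two distinct finite poles, then our construction does not apply, and $\beta_f(k)$ may grow much faster than $\log\log k$.

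One can also ask about iterated sums of finite subsets of an arbitrary plane algebraic curve. Curves of positive genus appear to need new ideas. After rescaling the coordinates, unbounded growth on the single curve $Y^2=X^3+1$ would imply that $Y^2=X^3+D$ has at most $N^{o(1)}$ integer solutions with $|X|,|Y|\leq N$, uniformly in $D\neq0$. As far as we know, this is open.

\end{document}
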